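# Hankel operators and the area of the range: the sharp Essén inequality and Sakai's planar conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be analytic in the unit disc, with $f(0)=0$, and suppose that its range has area at most $\pi$, counted *without* multiplicity. We prove that the boundary mean of $e^{|f|^2}$ is at most $e$, with equality exactly for inner functions. This determines the best constant in Essén's inequality and strengthens the recent sharp Chang–Marshall inequality of Frank and Ivanisvili. We also prove Sakai's conjecture $\|f\|_{H^4}\le1$, and we obtain sharp exponential inequalities for all standard Bergman weights and for orthonormal systems.

## 1. Introduction

Let $m$ be normalized arc length on the unit circle $\mathbb T$, and let $\|\cdot\|_p$ be the norm of $L^p(m)$. For $f=\sum a_kz^k$ analytic in the unit disc $\mathbb D$, put
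$$
\mathcal D(f)=\sum_{k\ge1}k|a_k|^2,\qquad A(f)=\frac1\pi\operatorname{Area}f(\mathbb D).
$$
The Dirichlet integral $\mathcal D(f)$ counts area with multiplicity, so $A(f)\le \mathcal D(f)$. An infinite Blaschke product has $A(f)\le1$ and $\mathcal D(f)=\infty$. Let $\mathcal D_0$ be the Hilbert space of functions with $f(0)=0$ and finite squared norm $\mathcal D(f)$.

### Previous results

**Area with multiplicity.** Chang and Marshall [CM] proved that $\int e^{|f|^2}dm$ is bounded on the unit ball of $\mathcal D_0$. Andreev and Matheson [AM] conjectured that the best bound is $e$. Frank and Ivanisvili [FI] proved this in October 2026.

**Area without multiplicity.** Suppose only that $f(0)=0$ and $A(f)\le1$.

- Alexander, Taylor and Ullman [ATU] proved $\|f\|_2\le1$.
- Sakai [S] proved $\|f\|_p\le1$ for $p\le5/2$ and conjectured it for $p\le4$. The conjecture is known under the stronger hypothesis $\mathcal D(f)\le1$.
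- Essén [E] proved that $\int e^{|f|^2}dm$ is bounded by an absolute constant.

These extremal problems were studied further by Matheson and Pruss [MP, Pr]. The obstacle to reducing them to $\mathcal D_0$ is that the range may remain multiply connected after circular symmetrization. To my knowledge, both the best constant in Essén's inequality and Sakai's conjecture have remained open.

### New results

For $\alpha>-1$, define the probability measure
$$d\sigma_\alpha=\frac{1+\alpha}{\pi}(1-|z|^2)^\alpha\,dx\,dy$$
on $\mathbb D$, and set $\sigma_{-1}=m$. Throughout, $\beta=2+\alpha$.

**Theorem 1 (sharp Essén inequality).** *Let $f$ be analytic in $\mathbb D$, with $f(0)=0$ and $A(f)\le1$. Then*
$$
\int_{\mathbb T}e^{|f|^2}\,dm\le e, \tag{1}
$$
*with equality if and only if $f$ is inner. More generally, for every $\alpha\ge-1$,*
$$
\int e^{\beta|f|^2}d\sigma_\alpha\le\int e^{\beta|z|^2}d\sigma_\alpha . \tag{2}
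$$
*No uniform bound holds if $\beta$ in the exponent is replaced by a larger number.*

For $\alpha=0$ the best constant is therefore $(e^2-1)/2$. Combining [FI] with Kulikov's contractive embedding [Ku] gives the larger bound $e^{\beta}$ in (2), and only when $\mathcal D(f)\le1$.

**Theorem 2 (Sakai's conjecture in the plane).** *If $f$ is analytic in $\mathbb D$, $f(0)=0$ and $A(f)<\infty$, then*
$$
\|f\|_4^4+\big(A(f)-\|f\|_2^2\big)^2\le A(f)^2 .
$$
*In particular, $\|f\|_p^2\le A(f)$ for $0<p\le4$. This fails for every $p>4$.*

Applied to universal covering maps, these theorems have the following meaning. If a plane domain contains $0$ and has area at most $\pi$, then the least harmonic majorants of $e^{|w|^2}$ and $|w|^4$ are at most $e$ and $1$, respectively, at the origin.

Theorem 1 follows from two further results.

**Theorem 3 (orthonormal systems).** *Let $f_1,\dots,f_n$ be orthonormal in $\mathcal D_0$, and let $\alpha\ge-1$. Then*
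$$
\int\exp\Big(\beta\sum_{j=1}^n|f_j|^2\Big)d\sigma_\alpha\le\int\exp\Big(\beta\sum_{j=1}^n\frac{|z|^{2j}}j\Big)d\sigma_\alpha . \tag{3}
$$
*Equality holds for $f_j=z^j/\sqrt j$. If $n=1$ and $\alpha=-1$, equality holds only for $f_1=cz$ with $|c|=1$.*

The case $n=1$, $\alpha=-1$ is the theorem of [FI] and is not claimed as new. The proof below does not use it.

**Theorem 4 (removing multiplicity).** *Let $f$ be nonconstant and analytic in $\mathbb D$, with $f(0)=0$ and $A(f)<\infty$. There is a univalent $F$ with $F(0)=0$ and $\mathcal D(F)\le A(f)$ such that*
$$
\int_{\mathbb T}\phi\big(\log|f(r\zeta)|\big)\,dm(\zeta)\le\int_{\mathbb T}\phi\big(\log|F(r\zeta)|\big)\,dm(\zeta) \tag{4}
$$
*for all $0<r<1$ and all convex nondecreasing $\phi:\mathbb R\to[0,\infty)$.*

Baernstein [B] proved this when the circular symmetrization of $f(\mathbb D)$ is simply connected. Our construction is in the spirit of Beurling's shove theorem and of the radial rearrangement conjecture of Matheson and Pruss (see [Pr]). We do not claim that $F$ can be taken starlike.

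### Method

We start from the idea of Olsen and Reguera [OR], which goes back to Khavinson [Kh]. A Hankel operator with antianalytic symbol is bounded sharply by an area, so evaluating it on a well-chosen function yields a sharp isoperimetric inequality. Olsen and Reguera prove $\|H_{\bar h}\|^2\le\mathcal D(h)/(2+\alpha)$ on the weighted Bergman spaces and deduce the Saint-Venant inequality.

We use the classical Hardy-space endpoint of this estimate, with new symbols and test functions. For Theorem 2 the symbol is $\bar f$ and the test function is $f/z$. For Theorem 3 on the circle, the symbol is built from a maximizer, and the Euler–Lagrange equation contradicts the Hankel bound unless that symbol is constant. The case $\alpha>-1$ and Theorem 4 use separate arguments.

## 2. Hankel operators and the proof of Theorem 2

Let $P:L^2(m)\to H^2$ be the orthogonal projection. For $h\in H^\infty$ and $g\in H^2$, put $H_{\bar h}g=(I-P)(\bar hg)$. We need two facts.

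First, if $h=\sum h_lz^l$, then $\|H_{\bar h}z^k\|_2^2=\sum_{l>k}|h_l|^2$. Summing over $k\ge0$ gives the Hilbert–Schmidt norm:
$$
\|H_{\bar h}\|_{HS}^2=\mathcal D(h). \tag{5}
$$

Second, Putnam's inequality [Pu] states that if $T^*T-TT^*\ge0$, then $\pi\|T^*T-TT^*\|$ is at most the area of the spectrum of $T$. Multiplication by $h$ on $H^2$ has spectrum $\overline{h(\mathbb D)}$ and self-commutator $H_{\bar h}^*H_{\bar h}$. Hence
$$
\|H_{\bar h}\|^2\le\frac1\pi\operatorname{Area}\overline{h(\mathbb D)}. \tag{6}
$$

**Proof of Theorem 2.** Fix $r<1$, and put $h(z)=f(rz)$ and $v=|h|^2$ on $\mathbb T$. Since $\overline{h(\mathbb D)}\subset f(\mathbb D)$, (6) gives $\|H_{\bar h}\|^2\le A(f)$.

The function $h/z$ belongs to $H^2$, and $H_{\bar h}(h/z)=(I-P)(\bar zv)$. Since $v$ is real,
$$
\|H_{\bar h}(h/z)\|_2^2=\sum_{k\le0}|\hat v(k)|^2=\tfrac12\big(\|h\|_4^4+\|h\|_2^4\big).
$$
Therefore $\|h\|_4^4+\|h\|_2^4\le2A(f)\|h\|_2^2$. Complete the square and let $r\uparrow1$.

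For small $\varepsilon>0$, the univalent function $f=z+\varepsilon z^2$ has $A(f)=1+2\varepsilon^2$ and $\|f\|_p^2=1+\frac p2\varepsilon^2+O(\varepsilon^4)$. So the inequality fails for $p>4$. ∎

## 3. Proof of Theorem 3 on the circle

Write $v=\sum_{j=1}^n|f_j|^2$. This function is unchanged when a constant unitary matrix is applied to $(f_1,\dots,f_n)$. Fix $0<s<1$. We maximize $\int e^{sv}dm$ over orthonormal systems. For $n=1$, existence of a maximizer and a variational condition appear in [AM].

**Step 1: integrability.** The first Lebedev–Milin inequality [D, Chapter 5] states that $\int e^{2\operatorname{Re}g}dm\le e^{\mathcal D(g)}$ for $g\in\mathcal D_0$. Apply it to $g=\sqrt s\sum\xi_jf_j$, and integrate against the Gaussian density $\pi^{-n}e^{-|\xi|^2}$ on $\mathbb C^n$. This gives
$$
\int e^{sv}dm\le(1-s)^{-n}. \tag{7}
$$
Every $g\in\mathcal D_0$ is a polynomial plus a function of arbitrarily small norm. So (7) also implies $e^{c|g|^2}\in L^1(m)$ for every $c>0$. Together with Hölder's inequality, this justifies the differentiation under the integral in Step 3.

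**Step 2: existence of a maximizer.** The embedding $\mathcal D_0\subset L^2(m)$ is compact. Hence a maximizing sequence of systems has a subsequence converging weakly in $\mathcal D_0$ and almost everywhere on $\mathbb T$. By (7) with a slightly larger $s$, the integrands are uniformly integrable. The limit system therefore attains the supremum, and its Gram matrix is at most the identity.

Diagonalize this Gram matrix by a unitary change. Then normalize the nonzero functions and complete them to an orthonormal system of $n$ functions. This does not decrease $v$ at any point. Thus an orthonormal maximizer exists, and we fix one.

**Step 3: the Euler–Lagrange equation.** Put $u=e^{sv}$. After another unitary change,
$$
\int uf_j\bar f_k\,dm=\ell_j\delta_{jk},\qquad \ell_j>0. \tag{8}
$$
Let $g\in\mathcal D_0$ be a unit vector orthogonal to all the $f_k$. Replace $f_j$ by $f_j\cos\tau+g\sin\tau$ and differentiate at $\tau=0$. Doing the same with $ig$, we obtain $\int uf_j\bar g\,dm=0$. Together with (8), this gives
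$$
\int uf_j\bar g\,dm=\ell_j\langle f_j,g\rangle_{\mathcal D_0}\qquad\text{for all }g\in\mathcal D_0 .
$$
Taking $g=z^k$ yields $\widehat{uf_j}(k)=\ell_jk\hat f_j(k)$ for $k\ge1$. Since $uf_j\in L^2$, each $f_j$ belongs to the Sobolev algebra $W^{1,2}(\mathbb T)$, and so does $v$.

Let $\Theta=-i\,d/d\theta$, so that $\Theta z^k=kz^k$. We have shown that
$$
uf_j=\ell_j\Theta f_j+Q_j, \tag{9}
$$
where $Q_j$ is the orthogonal projection of $uf_j$ onto the frequencies $k\le0$.

**Step 4: the Hankel identity.** By (9), and because $u$ is real,
$$
\Theta v=\sum_j\big(\bar f_j\,\Theta f_j-f_j\,\overline{\Theta f_j}\big)=\sum_j\ell_j^{-1}\big(f_j\bar Q_j-\bar f_jQ_j\big).
$$
The function $f_j\bar Q_j$ has only positive frequencies, and its conjugate has only negative ones. Thus $v_+=\sum_{k\ge1}\hat v(k)z^k$ satisfies
$$
\Theta v_+=\sum_j\ell_j^{-1}f_j\bar Q_j .
$$
Define
$$
h=\exp\big(s\,\hat v(0)/2+s\,v_+\big)\in H^\infty\cap W^{1,2}(\mathbb T).
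$$
Then $|h|^2=u$ on $\mathbb T$ and $\Theta h=sh\,\Theta v_+$. Hence
$$
\mathcal D(h)=\int\bar h\,\Theta h\,dm=s\sum_j\ell_j^{-1}\int uf_j\bar Q_j\,dm=s\sum_j\ell_j^{-1}\|Q_j\|_2^2 .
$$
By (8), the functions $e_j=\ell_j^{-1/2}hf_j/z$ are orthonormal in $H^2$. They satisfy
$$
H_{\bar h}e_j=\ell_j^{-1/2}(I-P)(\bar zuf_j)=\ell_j^{-1/2}\bar zQ_j .
$$
Using (5), we conclude that
$$
\mathcal D(h)=s\sum_{j=1}^n\|H_{\bar h}e_j\|_2^2\le s\|H_{\bar h}\|_{HS}^2=s\,\mathcal D(h). \tag{10}
$$

**Step 5: conclusion.** Since $s<1$ and $\mathcal D(h)<\infty$, the function $h$ is constant. So $v$ is constant on $\mathbb T$, equal to $\sum\|f_j\|_2^2$.

The quadratic form $\|g\|_2^2$ on $\mathcal D_0$ has eigenvalues $1,\frac12,\frac13,\dots$. Ky Fan's principle says that its sum over $n$ orthonormal vectors is at most the sum of its $n$ largest eigenvalues. Therefore every orthonormal system satisfies
$$
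\int e^{sv}dm\le\exp\Big(s\sum_{j=1}^n\frac1j\Big).
$$
Letting $s\uparrow1$ proves (3) for $\alpha=-1$.

**Step 6: equality when $n=1$.** Suppose that $\int e^{|f_1|^2}dm=e$. Then $f_1$ is a maximizer for $s=1$, and Steps 3 and 4 apply with $s=1$. Equality in (10) forces $H_{\bar h}$ to vanish on $e_1^\perp$.

Suppose that $h$ is nonconstant. Then $H_{\bar h}$ has rank one, so $h$ is rational by Kronecker's theorem. The kernel $e_1^\perp$ is invariant under multiplication by $z$. Hence $e_1$ is an eigenvector of the backward shift, that is, $e_1=c/(1-az)$ with $|a|<1$. It follows that $f_1$ is rational.

On $\mathbb T$, the functions $|h|^2$ and $|f_1|^2$ therefore agree with rational functions $U$ and $V$. The identity $U=e^V$ extends by analytic continuation. A pole of $V$ on the sphere would be an essential singularity of $U$, so $V$ is constant. Then $h$ is constant, a contradiction.

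Thus $h$ and $|f_1|$ are constant on $\mathbb T$, and $\|f_1\|_2^2=1=\mathcal D(f_1)$. This forces $f_1=cz$ with $|c|=1$. ∎

## 4. Proof of Theorem 3 for $\alpha>-1$

Let $d\mu=\pi^{-1}(1-|z|^2)^{-2}dx\,dy$ be the hyperbolic measure. The first lemma uses the level-set method, as in [Ku]. The second is the Borsuk–Ulam argument of Fisher and Micchelli [FM].

**Lemma 5.** *Let $b$ be a Blaschke product of degree $d$, where $1\le d\le j$. Let $E\subset\mathbb D$ be compact, and let $E^\#$ be the disc centred at $0$ with $\mu(E^\#)=\mu(E)$. Then*
$$\int_E|b|^2d\mu\ge\int_{E^\#}|z|^{2j}d\mu .$$

*Proof.* Put $g=-\log|b|$ and $\omega(s)=\mu\{g>s\}$ for $s>0$. At a regular value $s$, the flux $\int_{g=s}|\nabla g|\,|dz|$ equals $2\pi d$. The hyperbolic isoperimetric inequality gives the first inequality below. Cauchy–Schwarz and the coarea formula give the second:
$$
4\pi^2\omega(1+\omega)\le\Big(\int_{g=s}\frac{|dz|}{1-|z|^2}\Big)^2\le2\pi d\cdot(-\pi\omega').
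$$
So the positive increasing function $\log(1+1/\omega)$ has derivative at least $2/j$ almost everywhere. Hence
$$
\mu\{|b|<e^{-s}\}\le(e^{2s/j}-1)^{-1}=\mu\{|z|^j<e^{-s}\}.
$$
It follows that
$$
\int_E|b|^2d\mu\ge\int_0^1\big(\mu(E)-\mu\{|z|^{2j}<y\}\big)_+dy=\int_{E^\#}|z|^{2j}d\mu .\qquad∎
$$

**Lemma 6.** *Given $j-1$ linear functionals on the analytic functions in $\mathbb D$, continuous under locally uniform convergence, there is a Blaschke product of degree at most $j-1$ annihilated by all of them. Unimodular constants count as Blaschke products of degree zero.*

*Proof.* Let $c$ be a unit vector in $\mathbb C^j$. By the Carathéodory–Fejér theorem, there is a unique function of least $H^\infty$ norm whose first $j$ Taylor coefficients are $c$. It has the form $\kappa(c)B_c$, where $\kappa(c)>0$ and $B_c$ is a Blaschke product of degree at most $j-1$.

The minimal norm $\kappa$ is a norm on $\mathbb C^j$, hence continuous. Uniqueness and Montel's theorem show that $c\mapsto B_c$ is odd and continuous. Applying the functionals gives a continuous odd map $S^{2j-1}\to\mathbb C^{j-1}$. This map has a zero by the Borsuk–Ulam theorem. ∎

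Now put
$$
R=\log\frac1{1-|z|^2}-\sum_{j\le n}|f_j|^2,\qquad R_0=\sum_{j>n}\frac{|z|^{2j}}j .
$$
Bessel's inequality, applied to the reproducing kernel of $\mathcal D_0$, gives $R\ge0$.

Let $E\subset\mathbb D$ be compact with $\mu(E)>0$. The form $\int_E|g|^2d\mu$ defines a positive operator on $\mathcal D_0$. Its trace, computed in the basis $z^k/\sqrt k$, is $\int_E\log\frac1{1-|z|^2}d\mu$. Let $\lambda_1\ge\lambda_2\ge\dots>0$ be its eigenvalues, with orthonormal eigenfunctions $\varphi_i$.

For each $j$, Lemma 6 provides a Blaschke product $b=zB$ of degree at most $j$ with $\int_Eb\bar\varphi_i\,d\mu=0$ for $i<j$. Thus $b$ is orthogonal in $\mathcal D_0$ to $\varphi_1,\dots,\varphi_{j-1}$. Since $\mathcal D(b)=\deg b\le j$, Lemma 5 gives
$$
j\lambda_j\ge\int_E|b|^2d\mu\ge\int_{E^\#}|z|^{2j}d\mu .
$$
By Ky Fan's principle,
$$
\int_ER\,d\mu\ge\sum_{j>n}\lambda_j\ge\int_{E^\#}R_0\,d\mu .
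$$
Hence $\int_E(c-R)\,d\mu\le\int_{\mathbb D}(c-R_0)_+d\mu$ for every $c>0$. Taking the supremum over $E$ gives
$$
\int_{\mathbb D}(c-R)_+d\mu\le\int_{\mathbb D}(c-R_0)_+d\mu .
$$
Multiply by $\beta^2e^{-\beta c}$ and integrate over $c>0$. The result is $\int e^{-\beta R}d\mu\le\int e^{-\beta R_0}d\mu$, which is (3) after multiplication by $1+\alpha$. ∎

## 5. Proof of Theorem 4

For a continuous function $u(t,\theta)$ that is $2\pi$-periodic in $\theta$, define
$$
u^*(t,\theta)=\sup_{|E|=2\theta}\int_Eu(t,\varphi)\,d\varphi,\qquad0\le\theta\le\pi,
$$
where $E$ ranges over measurable subsets of $[-\pi,\pi]$. We use Baernstein's theorem [B, Theorem A]: *if $u$ is subharmonic, then $u^*$ is continuous on $\mathbb R\times[0,\pi]$ and subharmonic in the interior.*

All Green functions below have pole $\log(1/|w|)$ at $0$ and are extended by zero outside their domains.

**Proposition 7.** *Let $\Omega\ni0$ be a bounded domain, regular for the Dirichlet problem, whose complement has finitely many components. There is a bounded simply connected domain $\widetilde\Omega\ni0$ with $\operatorname{Area}\widetilde\Omega\le\operatorname{Area}\Omega$ such that the Green functions $G$ and $\widetilde G$ satisfy*
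$$
\int_{-\pi}^{\pi}\big(G(e^{t+i\theta})-s\big)_+d\theta\le\int_{-\pi}^{\pi}\big(\widetilde G(e^{t+i\theta})-s\big)_+d\theta\qquad(t\in\mathbb R,\ s\ge0). \tag{11}
$$

*Proof.* Put $u(t,\theta)=G(e^{t+i\theta})$. This function is continuous, nonnegative and subharmonic. Let $2a(t)$ be the angular measure of $\Omega\cap\{|w|=e^t\}$, and let $e^b=\sup_\Omega|w|$. The function $a$ is lower semicontinuous and is positive exactly on $(-\infty,b)$.

Put $N(t)=u^*(t,\pi)$. This function is convex and nonnegative, and it vanishes for $t\ge b$. Hence it is nonincreasing. Moreover,
$$
u^*(t,\theta)\le N(t),\quad\text{with equality for }\theta\ge a(t). \tag{12}
$$

**Step 1: the new domain.** The set $\{\log|w|:w\notin\Omega\}$ is a finite union of disjoint closed intervals. List them in increasing order as
$$
X_0=[p_0,q_0],\ \dots,\ X_{k-1}=[p_{k-1},q_{k-1}],\ X_k=[p_k,\infty).
$$
Then $p_k\le b$, and $a=\pi$ off these intervals. We close the gaps by sliding the intervals to the right. Define
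$$
L_i=\sum_{j>i}(p_j-q_{j-1}),\qquad C_i=\sum_{j>i}\big(N(q_{j-1})-N(p_j)\big),\qquad y_i=p_i+L_i .
$$
We have $L_i,C_i\ge0$ and $L_k=C_k=0$. The intervals $Y_i=X_i+L_i$ abut and cover $[y_0,\infty)$.

Set $\tilde a(t)=\pi$ for $t<y_0$. For $t\ge y_0$, set
$$
\tilde a(t)=\min\{a(t-L_i):\ t\in Y_i\}.
$$
This function is also lower semicontinuous and positive exactly on $(-\infty,b)$. Thus
$$
\widetilde\Omega=\{|w|<e^{y_0}\}\cup\{e^{t+i\theta}:|\theta|<\tilde a(t)\}
$$
is a bounded domain. Its complement is a union of circular arcs meeting the ray $(-\infty,-e^{y_0}]$, and it contains that ray. So $\widetilde\Omega$ is simply connected.

Both domains lie in the disc $\{|w|<e^b\}$. The area of this disc omitted by $\Omega$ is
$$\sum_i\int_{X_i\cap(-\infty,b)}2\big(\pi-a(t)\big)e^{2t}dt .$$
For $\widetilde\Omega$, the $i$th term is multiplied by $e^{2L_i}\ge1$. Hence $\operatorname{Area}\widetilde\Omega\le\operatorname{Area}\Omega$.

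**Step 2: a subsolution.** Define
$$
\Lambda_i(t,\theta)=u^*(t-L_i,\theta)-C_i,\qquad\Lambda=\max_{0\le i\le k}\Lambda_i .
$$
The function $\Lambda$ is continuous on the closed strip and subharmonic inside it. Also $\Lambda\ge\Lambda_k=u^*$ and $\Lambda(t,0)=0$.

For $1\le j\le k$,
$$
\Lambda_{j-1}(t,\pi)-\Lambda_j(t,\pi)=N(t-L_{j-1})-N(t-L_j)-\big(N(q_{j-1})-N(p_j)\big).
$$
This difference vanishes at $t=y_j$, and it is nonincreasing in $t$ because $N$ is convex. Consequently $\Lambda(t,\pi)=\Lambda_i(t,\pi)$ for $t\in Y_i$, and $\Lambda(t,\pi)=\Lambda_0(t,\pi)$ for $t\le y_0$. By (12),
$$
\Lambda(t,\theta)=\Lambda_i(t,\theta)=N(t-L_i)-C_i\qquad\text{if }t\in Y_i\text{ and }\theta\ge a(t-L_i). \tag{13}
$$
In particular, $\Lambda(t,\cdot)$ is constant on $[\tilde a(t),\pi]$.

**Step 3: comparison.** Put $\tilde u(t,\theta)=\widetilde G(e^{t+i\theta})$ and
$$
V(t,\theta)=\int_{-\theta}^{\theta}\tilde u(t,\varphi)\,d\varphi .
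$$
The function $V$ is continuous, nondecreasing in $\theta$, and constant in $\theta$ on $[\tilde a(t),\pi]$. Differentiating under the integral shows that it is harmonic in the open set $\{0<\theta<\tilde a(t)\}$.

Fix $\varepsilon>0$ and put $W=\Lambda-V-\varepsilon\theta$. We claim that $W\le0$. Suppose instead that $\sup W>0$.

We first check that the supremum is attained. We have $W\le0$ when $\theta=0$ or $t\ge b$. As $t\to-\infty$, there are constants $\gamma,\tilde\gamma$ such that $u=\gamma-t+o(1)$ and $\tilde u=\tilde\gamma-t+o(1)$ uniformly. Hence $W(t,\cdot)$ converges uniformly to
$$
W_\infty(\theta)=\max_i\big[2\theta(\gamma+L_i-\tilde\gamma)-C_i\big]-\varepsilon\theta .
$$
This function is convex and vanishes at $0$. By the mean value property,
$$
W(t,\pi)=W_\infty(\pi)\qquad(t\le y_0). \tag{14}
$$
Thus $W_\infty\le\max\{0,W(y_0,\pi)\}$, and the supremum of $W$ is attained at a finite point.

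Choose a maximum point $(t_0,\theta_0)$ with $t_0$ as large as possible. Then $\theta_0>0$, and three cases are excluded at once.

- If $\theta_0<\tilde a(t_0)$, then $W$ is subharmonic near this point, hence constant near it. This contradicts the choice of $t_0$.
- If $\theta_0>\tilde a(t_0)$, the point is not a maximum, since $W(t_0,\cdot)$ is strictly decreasing on $[\tilde a(t_0),\pi]$.
- If $\theta_0=\tilde a(t_0)$ and $t_0<y_0$, then $\theta_0=\pi$, and (14) contradicts the choice of $t_0$.

Therefore $\theta_0=a(x)$, where $x=t_0-L_i\in X_i$ for some $i$. The continuous function $u(x,\cdot)$ is positive on a set of measure $2\theta_0$, and it has a zero because $x\in X_i$. So the set $\{0<u(x,\cdot)<\varepsilon/4\}$ has positive measure.

For small $\delta>0$, remove from $\{u(x,\cdot)>0\}$ a portion of that set of measure $2\delta$. This shows that
$$
u^*(x,\theta_0-\delta)\ge N(x)-\varepsilon\delta/2 .
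$$
Using $\Lambda\ge\Lambda_i$, (13) and the monotonicity of $V$, we get
$$
W(t_0,\theta_0-\delta)\ge W(t_0,\theta_0)+\varepsilon\delta/2 .
$$
This contradiction proves the claim.

Letting $\varepsilon\downarrow0$ gives $u^*\le\Lambda\le V\le\tilde u^*$. Finally,
$$\int_{-\pi}^{\pi}\big(u(t,\varphi)-s\big)_+d\varphi=\max_{0\le\theta\le\pi}\big(u^*(t,\theta)-2s\theta\big),$$
and the same identity holds for $\tilde u$. This proves (11). ∎

**Proof of Theorem 4.** Fix $0<\rho<1$, and put $g(z)=f(\rho z)$ and $K=g(\overline{\mathbb D})$. Take a square grid so fine that every closed square meeting $K$ lies in $f(\mathbb D)$. Delete from the plane all closed squares that miss $K$, and let $\Omega$ be the remaining component that contains $K$. Then $\Omega\subset f(\mathbb D)$, and $\Omega$ satisfies the hypotheses of Proposition 7.

Let $F_\rho$ map $\mathbb D$ conformally onto $\widetilde\Omega$, with $F_\rho(0)=0$. Then $\mathcal D(F_\rho)\le A(f)$.

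For $w\ne0$, define the counting function, with multiplicities,
$$\mathcal N_g(r,w)=\sum_{g(z)=w}\log^+\frac r{|z|}.$$
Lindelöf's principle states that $\mathcal N_g(1,w)\le G(w)$. If $\mathcal N_g(r,w)>0$, then some preimage of $w$ lies in $|z|<r$, so $\mathcal N_g(1,w)\ge\mathcal N_g(r,w)+\log(1/r)$. Consequently,
$$
\mathcal N_g(r,w)\le\big(G(w)-\log\tfrac1r\big)_+,\qquad\text{while}\qquad\mathcal N_{F_\rho}(r,w)=\big(\widetilde G(w)-\log\tfrac1r\big)_+ .
$$
Since $g(0)=0$, averaging Jensen's formula for $g-w$ over $|w|=e^t$ gives Cartan's identity
$$
\int_{\mathbb T}\big(\log|g(r\zeta)|-t\big)_+dm(\zeta)=\frac1{2\pi}\int_{-\pi}^{\pi}\mathcal N_g(r,e^{t+i\theta})\,d\theta .
$$
The same identity holds for $F_\rho$. By (11),
$$
\int_{\mathbb T}\big(\log|f(\rho r\zeta)|-t\big)_+dm\le\int_{\mathbb T}\big(\log|F_\rho(r\zeta)|-t\big)_+dm\qquad(t\in\mathbb R,\ 0<r<1).
$$

The functions $F_\rho$ are bounded in $\mathcal D_0$. Along a sequence $\rho\uparrow1$, they converge locally uniformly to some $F$ with $\mathcal D(F)\le A(f)$, and the last inequality passes to the limit. It shows that $F\not\equiv0$, so $F$ is univalent by Hurwitz's theorem.

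Every admissible $\phi$ has the form $\phi(x)=\phi(-\infty)+\int(x-t)_+\,d\nu(t)$ with $\nu\ge0$. Integrating in $t$ gives (4). ∎

## 6. Proof of Theorem 1

We may assume that $f$ is nonconstant. Take $F$ from Theorem 4, so that $0<\mathcal D(F)\le1$. Apply (4) with $\phi(x)=\exp(\beta e^{2x})$.

If $\alpha>-1$, integrate in $r$. If $\alpha=-1$, let $r\uparrow1$. The means then converge to the boundary integrals, as one sees by expanding the exponential and using monotone convergence of the $H^{2k}$ means. In both cases, Theorem 3 with $n=1$ gives
$$
\int e^{\beta|f|^2}d\sigma_\alpha\le\int e^{\beta|F|^2}d\sigma_\alpha\le\int e^{\beta|F|^2/\mathcal D(F)}d\sigma_\alpha\le\int e^{\beta|z|^2}d\sigma_\alpha .
$$
This proves (1) and (2).

Suppose that equality holds in (1). Then $\mathcal D(F)=1$, and Theorem 3 gives $F=cz$ with $|c|=1$. Now (4) with $\phi(x)=x_+$ shows that $|f|\le1$ in $\mathbb D$. Equality in (1) then forces $|f|=1$ almost everywhere on $\mathbb T$, so $f$ is inner. Conversely, every inner function vanishing at $0$ has $A(f)\le1$ and gives equality.

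Finally, for $0<a<1$ consider Beurling's functions
$$f_a(z)=L^{-1/2}\log\frac1{1-az},\qquad L=\log\frac1{1-a^2}.$$
They satisfy $A(f_a)\le\mathcal D(f_a)=1$. On the set $\{|1-z|<1-a\}$ we have $|1-az|\le1-a^2$, and hence $|f_a|^2\ge L$. This set has $\sigma_\alpha$-measure comparable to $(1-a)^\beta$. Thus $\int e^{c|f_a|^2}d\sigma_\alpha\to\infty$ as $a\uparrow1$ whenever $c>\beta$. ∎
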